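\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{len}

\begin{document}

\title[Functionals on curves and exponential mixing]{Functionals on curves and exponential mixing for surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buzzi, Crovisier and Sarig proved that the measure of maximal entropy of a topologically mixing $C^\infty$ surface diffeomorphism with positive entropy has exponential decay of correlations. We give a short proof. The diffeomorphism acts on the additive functionals of curves that are H\"older continuous for the Fr\'echet distance, and we show that this action is quasi-compact. The argument starts from the known uniqueness and mixing of the measure. It constructs no Pesin blocks and no symbolic model, and it does not use the continuity of Lyapunov exponents.
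\end{abstract}

\maketitle
\tableofcontents

\section{Functionals on Curves and Main Results}

\subsection{Introduction}
For a uniformly hyperbolic map, exponential mixing can be read off from the spectrum of a transfer operator. The operator acts either on a symbolic model, or on a space of objects that can be integrated along curves tangent to an invariant cone field. A general surface diffeomorphism has no invariant cones, and so far it has been treated by the first method.

We show that the second method also works, provided one uses \emph{all} smooth curves, including those with folds and cusps. This gives a short proof of the main theorem of Buzzi, Crovisier and Sarig \cite[Thm 1.1]{BCS3}.

\begin{theorem}\label{t.main}
Suppose that $f$ is a $C^\infty$ diffeomorphism of a closed surface $M$, that $f$ is topologically mixing, and that $h_{\rm top}(f)>0$. Denote its measure of maximal entropy by $\mu$. To each $\beta>0$ correspond constants $C>1$ and $\theta\in(0,1)$ such that
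$$
\left|\int\vf\cdot(\psi\circ f^n)\,d\mu-\int\vf\,d\mu\int\psi\,d\mu\right|\le C\|\vf\|_\beta\|\psi\|_\beta\,\theta^n
$$
for all $n\ge0$ and all $\beta$-H\"older functions $\vf,\psi:M\to\R$. Here $\|\vf\|_\beta$ is the sum of $\sup|\vf|$ and the $\beta$-H\"older constant of $\vf$.
\end{theorem}

\subsubsection*{Standing Assumptions and Notation}
Throughout, $f$ and $\mu$ are as in the theorem, and $h:=h_{\rm top}(f)$. We write $\nu(F):=\int F\,d\nu$ and $S_nF:=\sum_{k<n}F\circ f^k$.

We embed $M$ smoothly in some $\R^D$, give it the induced Riemannian metric, and measure distances by the Euclidean norm $|\cdot|$. This replaces the H\"older norms by equivalent ones. Fix $\Lambda\ge h$ such that $f$ and $f^{-1}$ are $e^\Lambda$-Lipschitz.

Replacing $f$ by $f^{-1}$ only exchanges $\vf$ and $\psi$ in Theorem \ref{t.main}. So we may and do assume that
\begin{equation}\label{e.det}
\int\log|\det Df|\,d\mu\le0 .
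\end{equation}
The letter $C$ denotes constants that may change from line to line. They do not depend on the time $n$, nor, unless a curve has been fixed, on the curves involved.

\subsection{The Transfer Operator}
A \emph{curve} is a $C^\infty$ map $\sigma:I\to M$ on a compact interval of length $|I|>0$. It need not be injective or immersed. Its restrictions to subintervals are its \emph{arcs}. For an integer $r\ge2$, let
$$
\|\sigma\|_r:=\max_{1\le s\le r}|I|^s\sup_I|\sigma^{(s)}| .
$$
This number is unchanged by affine reparametrization, and
\begin{equation}\label{e.restrict}
\|\sigma|_J\|_r\le\frac{|J|}{|I|}\,\|\sigma\|_r\qquad(J\subset I).
\end{equation}
We call $\sigma$ \emph{$r$-unit} (or just \emph{unit}) if $\|\sigma\|_r\le1$. Arcs of unit curves are unit, and every curve can be cut into finitely many unit arcs. When we pick a unit curve, we parametrize it by $[0,1]$.

A \emph{matching} of two curves $\sigma,\tau$ is an increasing homeomorphism $g$ from the domain of $\sigma$ onto that of $\tau$. The \emph{Fr\'echet distance} is the pseudo-metric
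$$
d_F(\sigma,\tau):=\inf_g\,\sup|\sigma-\tau\circ g| .
$$

\begin{definition}
Let $r\ge2$ and $0<\alpha\le\frac12$. The space $\B=\B_{r,\alpha}$ consists of the complex-valued functions $\Phi$ on the set of curves with the following properties:
\begin{enumerate}[(1)]
\item $\Phi(\sigma|_{[a,c]})=\Phi(\sigma|_{[a,b]})+\Phi(\sigma|_{[b,c]})$ whenever $a<b<c$;
\item for some $K\geq 0$, $|\Phi(\sigma)-\Phi(\tau)|\le K\,d_F(\sigma,\tau)^\alpha$ for all $r$-unit curves $\sigma,\tau$.
\end{enumerate}
The least such $K$ is denoted by $\|\Phi\|$. The \emph{transfer operator} is
$$
(L\Phi)(\sigma):=e^{-h}\,\Phi(f\circ\sigma).
$$
\end{definition}

The basic example of an element of $\B$ is the length, $\len(\sigma):=\int|\sigma'|$.

\begin{maintheorem}[Quasi-Compactness]\label{t.A}
There are $r$ and $\alpha$ for which $L$ is a bounded operator on the Banach space $\B$, with essential spectral radius less than one.
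\end{maintheorem}

\noindent
This is proved in \S\ref{s.QC}. The idea is as follows. After $n$ iterations, a unit curve breaks into about $e^{nh}$ unit arcs. On all but an exponentially small proportion of them, $f^n$ stretches the curve much more than it expands area. There $f^n$ contracts the normal direction, so nearby curves are brought closer in the Fr\'echet distance. The remaining arcs cost little if $\alpha$ is small.

Lipschitz functions $F$ multiply elements of $\B$, by integration along the curve (\S\ref{ss.mult}). In these terms the measure $\mu$ has the following description.

\begin{maintheorem}[The Measure of Maximal Entropy]\label{t.B}
For $\B$ as in Theorem \ref{t.A}, there are a non-negative $\Phi_*\in\B$ with $L\Phi_*=\Phi_*$, and a bounded linear functional $\ell$ on $\B$, such that $\mu(F)=\ell(F\Phi_*)$ for every Lipschitz function $F$.
\end{maintheorem}

\noindent
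This is proved in \S\ref{ss.MME}. Theorem \ref{t.main} follows in a few lines (\S\ref{ss.end}).

\subsection{Results Used Without Proof}\label{ss.inputs}
We rely on the following published results. The first three are also used in \cite{BCS3}.

\begin{enumerate}[(F1)]
\item \emph{Uniqueness and mixing} \cite[Main Theorem]{BCS1}. The map $f$ has exactly one measure of maximal entropy, and this measure is mixing.
\item \emph{Semi-continuity} \cite{N89}. The entropy $\nu\mapsto h(f,\nu)$ is upper semi-continuous on the compact set of invariant probability measures.
\item \emph{Variational principle} \cite[Ch.~9]{W}. Let $G$ be continuous and $\eps>0$. Consider the supremum of $\sum_{x\in X}e^{S_nG(x)}$ over the $(n+1,\eps)$-separated sets $X$. Its upper exponential growth rate is at most $P(G):=\sup_\nu\,[h(f,\nu)+\nu(G)]$.
\item \emph{Growth of curves} \cite{N88}. For every $h'<h$, some curve $\sigma$ satisfies
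$$\limsup_{n\to\infty}\tfrac1n\log\len(f^n\circ\sigma)>h'.$$
One can take a local unstable manifold of one of Katok's horseshoes \cite[Supplement]{KH}.
\item \emph{Hennion's theorem} \cite{H}. Let $L$ be a bounded operator on a Banach space, whose unit ball is totally bounded for a weaker norm $|\cdot|_0$. If
$$\|L^n\Phi\|\le C\rho^n\|\Phi\|+C_n|\Phi|_0$$
for all $n$ and $\Phi$, then the essential spectral radius of $L$ is at most $\rho$.
\end{enumerate}
Pesin theory and symbolic dynamics enter only through the proofs of these results. None of (F1)--(F4) gives a rate of mixing.

\subsection{Historical Context}
The proof in \cite{BCS3} has four stages. It begins with the theorem of \cite{BCS2} on the continuity of Lyapunov exponents. It deduces that measures of large entropy give definite mass to a fixed Pesin block, a property called strong positive recurrence (SPR). It then goes through the construction of Sarig's coding \cite{S} to transfer SPR to a countable Markov shift. Finally it applies the spectral gap theorem of Cyr and Sarig \cite{CS}.

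Burguet, Luo and Yang \cite{BLY} have since obtained SPR without \cite{BCS2}, from an entropy estimate based on Burguet's reparametrization lemma. This leaves the last two stages in place. Luo and Yang \cite{LY} extend the SPR approach to equilibrium states. The present proof uses none of the four stages. It does not recover the other results of \cite{BCS3}, such as the SPR property itself, or the results in finite smoothness and higher dimension.

Several of our ingredients have earlier sources. Lemmas \ref{l.poly} and \ref{l.yomdin} follow Yomdin \cite{Y}. The principle that a curve creates no entropy while its tangent vector is not expanded is due to \cite{BCS2}, where it concerns ``neutral blocks'', and to Burguet \cite{Bu}. Zang \cite{Z} has applied it to the growth of length. Lemma \ref{l.yomdin}(b) and Proposition \ref{p.bad} are a crude finite-time form of this principle. Lemma \ref{l.entropy}(2) is the usual large deviation bound, as in \cite{Ki}.

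Norms that compare nearby curves, and estimates that separate matched from unmatched pieces, come from Gou\"ezel and Liverani \cite{GL} and from Demers and Liverani \cite{DL}. Baladi and Demers \cite{BD} and Demers \cite{D} used them for measures of maximal entropy. The closest of these works is \cite{D}, which proves exponential mixing for piecewise hyperbolic maps. All four assume invariant cones. The functional $\Phi_*$ is an analogue of Margulis's measures \cite{M}, and the product $F\Phi$ is estimated as in Young's theory of integration \cite{Yo}.

As far as we know, two points are new. One is the cone-free space $\B$. The other is the use of \eqref{e.det} to obtain normal contraction from tangential expansion alone.

\subsection{Guide to the Paper}
Section \ref{s.count} counts the unit arcs in the iterates of a curve. Section \ref{s.QC} turns these counts into a Lasota--Yorke inequality. Section \ref{s.mixing} identifies $\mu$ and proves Theorem \ref{t.main}.

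\section{Counting Unit Arcs}\label{s.count}

\begin{definition}
An \emph{$n$-cell} of a curve $\sigma$ is a compact interval $J$ of parameters such that $f^k\circ\sigma|_J$ is $r$-unit for all $0\le k\le n$. For a set $E$ of parameters, $N_n^r(\sigma,E)$ is the least number of $n$-cells needed to cover $E$.
\end{definition}

We set $\delta_r:=2\Lambda/(r-1)$. Constants in this section may depend on $r$, except for the exponents called $c$.

\subsection{Yomdin's Estimate}

\begin{lemma}\label{l.poly}
For each $p\ge1$ there is an integer $K$ as follows. Let $A\ge1$ and $\eps>0$, and let $u:[0,1]\to\R^D$ be smooth with $|u^{(p)}|\le A\eps$. Then $\{|u|\le\eps\}$ is covered by at most $KA^{1/p}$ intervals $J$, on each of which $|J|^s|u^{(s)}|\le K\eps$ for $0\le s\le p$.
\end{lemma}

\begin{proof}
Cutting $[0,1]$ into $\lceil A^{1/p}\rceil$ equal parts and rescaling, we reduce to $A=1$. Let $Q$ be the Taylor polynomial of $u$ at $0$ of order $p-1$. Then $u-Q$ and its first $p$ derivatives are bounded by $\eps$. So $\{|u|\le\eps\}\subset\{|Q|<3\eps\}$.

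The latter set has at most $2p$ components, because $|Q|^2$ is a polynomial of degree less than $2p$. Let $J$ be the closure of one of them. Rescale $J$ to $[0,1]$, and use the equivalence of norms on polynomials of degree less than $p$. This gives $|J|^s|Q^{(s)}|\le K'\eps$ on $J$, with $K'$ independent of $Q$ and $J$. The bound for $u$ follows.
\end{proof}

\begin{lemma}\label{l.yomdin}
For each $r\ge2$ there are $\eps\in(0,1)$ and $C$ as follows. Let $\sigma$ be an $r$-unit curve, $n\ge0$ and $E\subset[0,1]$. Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $\diam f^k(\sigma(E))\le\eps$ for all $0\le k\le n$;
\item $|(f^k\circ\sigma)'|\le1$ on $E$ for all $0\le k\le n$.
\end{enumerate}
Then $N_n^r(\sigma,E)\le Ce^{\delta_rn}$.
\end{lemma}

\begin{proof}
Let $K$ be an integer that works in Lemma \ref{l.poly} for both $p=r$ and $p=r-1$. Choose $q\geq 1$ so large that $A:=2e^{q\Lambda}$ satisfies $K^2A^{1/(r-1)}\le e^{\delta_rq}$.

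Extend $f^q$ to a neighborhood of $M$ by composing it with the nearest point projection. The derivative of the extension has norm at most $e^{q\Lambda}$ at points of $M$. By the chain rule, if $\|\tau\|_r\le\eps\le1$ then $\|f^q\circ\tau\|_r\le e^{q\Lambda}\eps+C_{q,r}\eps^2$. Fix $\eps$ so small that this is at most $A\eps$.

For $0\le iq\le n$ we construct a cover $\mathcal J_i$ of $E$ by at most $\lceil1/\eps\rceil e^{\delta_rqi}$ intervals $J$ such that
$$
|J|\le\eps\quad\text{and}\quad\|f^{jq}\circ\sigma|_J\|_r\le\eps\quad(0\le j\le i).
$$
For $\mathcal J_0$, cut $[0,1]$ into $\lceil1/\eps\rceil$ equal parts.

Suppose $(i+1)q\le n$ and $J\in\mathcal J_i$. Let $\gamma$ be $f^{(i+1)q}\circ\sigma|_J$, rescaled to $[0,1]$, so that $\|\gamma\|_r\le A\eps$. In case (a), the parameters coming from $E$ lie in $\{|\gamma-y|\le\eps\}$ for some point $y$. In case (b) they lie in $\{|\gamma'|\le\eps\}$, because $|J|\le\eps$. Apply Lemma \ref{l.poly} to $u=\gamma-y$ with $p=r$ in the first case, and to $u=\gamma'$ with $p=r-1$ in the second. Either way, these parameters are covered by at most $KA^{1/(r-1)}$ intervals $J'$ with $\|\gamma|_{J'}\|_r\le K\eps$. Cutting each $J'$ into $K$ equal parts and using \eqref{e.restrict}, we obtain $\mathcal J_{i+1}$.

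Finally, let $J\in\mathcal J_{\lfloor n/q\rfloor}$ and $k\le n$. Writing $k=jq+k'$ with $0\le k'<q$, we see that $\|f^k\circ\sigma|_J\|_r$ is bounded in terms of $f$, $q$ and $r$. So $J$ is the union of a bounded number of $n$-cells.
\end{proof}

\subsection{Cells and Entropy}

\begin{lemma}\label{l.entropy}
The following estimates hold uniformly over $r$-unit curves $\sigma$ and $n\geq 0$.
\begin{enumerate}[(1)]
\item For every $r\ge2$, $\;N_n^r(\sigma,[0,1])\le Ce^{(h+2\delta_r)n}$.
\item Let $F:M\to\R$ be continuous and $a>\mu(F)$. There is $c>0$ such that, for every large enough $r$,
$$N_n^r\bigl(\sigma,\{S_nF\circ\sigma\ge an\}\bigr)\le Ce^{(h-c)n}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be continuous, and take $\eps$ from Lemma \ref{l.yomdin}. By (F3), a maximal $(n+1,\eps/2)$-separated subset of $\{S_nG\ge0\}$ has at most $Ce^{(P(G)+\delta_r)n}$ points. So $\{S_nG\circ\sigma\ge0\}$ is covered by that many sets satisfying condition (a) of Lemma \ref{l.yomdin}. Hence
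$$
N_n^r\bigl(\sigma,\{S_nG\circ\sigma\ge0\}\bigr)\le Ce^{(P(G)+2\delta_r)n}.
$$
The case $G=0$ is (1).

For (2), it suffices to find $t>0$ with $P(t(F-a))<h$, because $\delta_r\to0$. Fix $b\in(\mu(F),a)$. The invariant measures with $\nu(F)\ge b$ form a compact set that does not contain $\mu$. By (F1) and (F2), their entropies are bounded by some $h'<h$. Therefore
$$
P(t(F-a))\le\max\bigl\{h-t(a-b),\;h'+t\sup|F-a|\bigr\},
$$
which is less than $h$ for small $t>0$.
\end{proof}

\subsection{Good and Bad Parameters}

\begin{definition}
Let $\sigma$ be a unit curve. A parameter $t\in[0,1]$ is \emph{$n$-good} if
$$
|(f^n\circ\sigma)'(t)|\ge e^{nh/2}\quad\text{and}\quad|\det Df^n_{\sigma(t)}|\le e^{nh/4}.
$$
The $n$-good parameters form a closed set. We denote its complement by ${\rm Bad}_n(\sigma)$.
\end{definition}

\begin{proposition}\label{p.bad}
There is $c\in(0,h)$ such that, for every large enough $r$, all $r$-unit curves $\sigma$ and all $n\geq 0$,
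$$
N_n^r(\sigma,{\rm Bad}_n(\sigma))\le Ce^{(h-c)n}.
$$
\end{proposition}

\begin{proof}
For the parameters where the second condition fails, use \eqref{e.det} and Lemma \ref{l.entropy}(2), with $F=\log|\det Df|$ and $a=h/4$.

Let $v_k(t):=|(f^k\circ\sigma)'(t)|$. The parameters where the first condition fails are covered by the sets
$$
E_j:=\Bigl\{t:\ v_n(t)<e^{nh/2},\ \ v_j(t)=\max_{0\le k\le n}v_k(t)\Bigr\}\qquad(0\le j\le n).
$$
Put $\eta:=h/(4\Lambda)\le\frac14$. We claim that $N_n^r(\sigma,E_j)\le Ce^{((1-\eta)h+2\delta_r)n}$ for every $j$. Summing over $j$ and taking $r$ large then proves the proposition.

\smallskip\noindent
\emph{Case 1: $j\le(1-\eta)n$.} Cover $[0,1]$ by $Ce^{(h+2\delta_r)j}$ $j$-cells, using Lemma \ref{l.entropy}(1). Let $J$ be one of them, and let $\tau$ be the unit curve $f^j\circ\sigma|_J$, rescaled to $[0,1]$. At the parameters coming from $E_j$,
$$|(f^k\circ\tau)'|\le|\tau'|\le1\qquad(0\le k\le n-j).$$
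By Lemma \ref{l.yomdin}(b), they are covered by $Ce^{\delta_r(n-j)}$ $(n-j)$-cells of $\tau$. These correspond to $n$-cells of $\sigma$, and the claim follows.

\smallskip\noindent
\emph{Case 2: $j>(1-\eta)n$.} On $E_j$, for every $k\le n$,
$$v_k\le v_j\le e^{\Lambda(n-j)}v_n\le e^{3nh/4}.$$
Cut $[0,1]$ into $\lceil e^{3nh/4}\rceil$ equal intervals. After rescaling, Lemma \ref{l.yomdin}(b) applies to the part of $E_j$ in each of them. So $N_n^r(\sigma,E_j)\le Ce^{(3h/4+\delta_r)n}$, and the claim follows because $\frac34\le1-\eta$.
\end{proof}

\section{Quasi-Compactness (Theorem \ref{t.A})}\label{s.QC}

Take $c$ from Proposition \ref{p.bad}, and set $\alpha:=c/(2\Lambda)<\frac12$. Since $c$ does not depend on $r$, we can now fix $r$ so large that the proposition applies and $\delta:=\delta_r$ satisfies
\begin{equation}\label{e.constants}
\delta+\alpha\Lambda<c,\qquad 2\delta<\alpha h/4 .
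\end{equation}
From now on $\B=\B_{r,\alpha}$, and $\eps$ is the number given by Lemma \ref{l.yomdin} for this $r$.

\subsection{Basic Properties of $\B$}
Let $\kappa(\gamma)$ be the least number of unit arcs into which a curve $\gamma$ can be cut. It does not increase when we pass to an arc. If $\gamma$ is cut into $m$ arcs $\gamma_i$, then $\sum\kappa(\gamma_i)\le\kappa(\gamma)+m$. Also $\kappa(f^n\circ\sigma|_J)\le N_n^r(\sigma,J)$.

Let $\Phi\in\B$. It takes the same value on unit curves at Fr\'echet distance zero. So by additivity it is invariant under increasing affine reparametrizations, and it vanishes on constant curves. Comparing a unit curve with a constant one gives $|\Phi(\sigma)|\le\|\Phi\|(\diam\sigma)^\alpha$. In particular the \emph{weak norm}
$$
|\Phi|_0:=\sup\{|\Phi(\sigma)|:\sigma\text{ unit}\}
$$
is at most $\|\Phi\|$. For arbitrary curves $\gamma,\wt\gamma$ we obtain
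\begin{gather}
|\Phi(\gamma)|\le\kappa(\gamma)|\Phi|_0,\qquad|\Phi(\gamma)|\le\kappa(\gamma)\|\Phi\|(\diam\gamma)^\alpha,\label{e.one}\\
|\Phi(\gamma)-\Phi(\wt\gamma)|\le\bigl(\kappa(\gamma)+\kappa(\wt\gamma)\bigr)\|\Phi\|\,d_F(\gamma,\wt\gamma)^\alpha.\label{e.two}
\end{gather}
To see \eqref{e.two}, fix a matching and use it to cut each curve at the cut points of both. This gives at most $\kappa(\gamma)+\kappa(\wt\gamma)$ matched pairs of unit arcs.

By \eqref{e.one}, evaluation on any curve is continuous on $\B$. A Cauchy sequence in $\B$ therefore converges pointwise, and it follows that $\B$ is a Banach space. By \eqref{e.one}, \eqref{e.two} and Lemma \ref{l.entropy}(1), $L$ is bounded for both norms.

Unit curves are $1$-Lipschitz on $[0,1]$, so they form a totally bounded set for $d_F$. On this set, the elements of the unit ball of $\B$ are uniformly bounded and equicontinuous. By the Arzel\`a--Ascoli theorem, that ball is totally bounded for $|\cdot|_0$.

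\subsection{Sliding Along Good Arcs}
Two close curves are compared by a matching. After $n$ iterations, matched points may have drifted apart along the curves. The next lemma corrects this drift, at the cost of discarding four short arcs.

\begin{lemma}\label{l.slide}
For every $n$ there is $d_n>0$ as follows. Let $0<d\le d_n$ and $\Delta:=e^{\Lambda n}d$. Let $g$ be a matching of unit curves $\sigma,\tau$ with $|\sigma-\tau\circ g|\le d$. Let $J$ be an interval such that $J$ is $n$-good for $\sigma$, $g(J)$ is $n$-good for $\tau$, and $\len(f^n\circ\sigma|_J)\ge10\Delta$.

Then one can remove an arc of diameter at most $6\Delta$ from each end of $f^n\circ\sigma|_J$ and of $f^n\circ\tau|_{g(J)}$, so that the remaining curves are at Fr\'echet distance at most $2e^{-nh/4}d$.
\end{lemma}

\begin{proof}
In this proof the constants in $O(\cdot)$ depend on $n$, but not on the curves or on $d$. We take $d$ small in terms of these constants.

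Both image curves have speed at least $1$ and second derivative $O(1)$. Let $\gamma$ and $\wt\gamma$ be their parametrizations by arc length, with $\gamma$ defined on $[0,T]$. Then $\gamma''$ and $\wt\gamma''$ are $O(1)$. We still write $g$ for the induced matching, so that $|\gamma-\wt\gamma\circ g|\le\Delta$.

\smallskip\noindent
\emph{Step 1: $\langle\gamma'(s),\wt\gamma'(g(s))\rangle\ge\frac12$ for all $s$.} Choose an interval $[s_1,s_2]\ni s$ of length $10\Delta$. The matching arc of $\wt\gamma$ has diameter at most $12\Delta$. An arc of length $13\Delta$ has a chord of length $13\Delta-O(d^2)$, so $l:=g(s_2)-g(s_1)<13\Delta$. The chords of the two arcs are
$$10\Delta\,\gamma'(s)+O(d^2)\quad\text{and}\quad l\,\wt\gamma'(g(s))+O(d^2),$$
and they differ by at most $2\Delta$. Taking the inner product with $\gamma'(s)$ gives
$$l\,\langle\gamma'(s),\wt\gamma'(g(s))\rangle\ge8\Delta-O(d^2)\ge7\Delta,$$
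which proves the claim.

\smallskip\noindent
\emph{Step 2: a new matching.} Let $H(p,t):=\frac12|\gamma(p)-\wt\gamma(t)|^2$. Suppose $s\in[3\Delta,T-3\Delta]$, $t=g(s)$ and $|p-s|\le3\Delta$. By Step 1,
$$
\partial_p^2H=1+O(d)>0,\qquad\partial_t\partial_pH=-\langle\gamma'(p),\wt\gamma'(t)\rangle\le-\tfrac12+O(d)<0 .
$$
The distance $|\gamma(p)-\wt\gamma(t)|$ is at most $\Delta$ at $p=s$, and at least $2\Delta-O(d^2)$ at $p=s\pm3\Delta$. So it has a unique minimum point $p(t)$ in $[s-3\Delta,s+3\Delta]$, and this point is interior. By the implicit function theorem, $p(t)$ is differentiable, with
$$p'=-\partial_t\partial_pH/\partial_p^2H>0.$$
Thus $p$ matches $\wt\gamma|_{[g(3\Delta),g(T-3\Delta)]}$ with an arc of $\gamma$. The two arcs of $\gamma$ left over have length at most $6\Delta$. The two arcs of $\wt\gamma$ left over have diameter at most $5\Delta$.

\smallskip\noindent
\emph{Step 3: the new distance.} With $s$ and $t$ as above, let $x:=f^{-n}(\gamma(s))$ and $y:=f^{-n}(\wt\gamma(t))$, so that $|x-y|\le d$. Let $v$ be the orthogonal projection of $y-x$ on $T_xM$. Write
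$$
Df^n_xv=\xi\,\gamma'(s)+w,\qquad w\perp\gamma'(s),\quad|\xi|\le\Delta .
$$
Let $u$ be the unit tangent vector of $\sigma$ at the parameter corresponding to $s$. This parameter is good and $|\sigma'|\le1$, so $|Df^n_xu|\ge e^{nh/2}$. Computing the area of the parallelogram spanned by $Df^n_xu$ and $Df^n_xv$ in two ways, we get
$$
|w|\cdot|Df^n_xu|=|\det Df^n_x|\cdot|u\wedge v|\le e^{nh/4}d .
$$
Hence $|w|\le e^{-nh/4}d$. By Taylor's formula,
$$
\wt\gamma(t)=\gamma(s)+Df^n_xv+O(d^2)=\gamma(s+\xi)+w+O(d^2).
$$
Since $p(t)$ minimizes the distance, $|\gamma(p(t))-\wt\gamma(t)|\le|w|+O(d^2)\le2e^{-nh/4}d$.
\end{proof}

\subsection{The Lasota--Yorke Inequality}
In view of (F5), the following proposition completes the proof of Theorem \ref{t.A}.

\begin{proposition}\label{p.LY}
There are $\rho<1$, $C$ and a sequence $(C_n)$ such that
$$\|L^n\Phi\|\le C\rho^n\|\Phi\|+C_n|\Phi|_0\qquad(n\geq 1,\ \Phi\in\B).$$
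\end{proposition}

\begin{proof}
Fix $n$, and decrease $d_n$ so that $12e^{2\Lambda n}d_n\le\eps$. Let $\sigma,\tau$ be unit curves, and put $\gamma:=f^n\circ\sigma$ and $\wt\gamma:=f^n\circ\tau$. By Lemma \ref{l.entropy}(1),
\begin{equation}\label{e.total}
\kappa(\gamma)+\kappa(\wt\gamma)\le Ce^{(h+2\delta)n}.
\end{equation}
If $d_F(\sigma,\tau)\ge d_n$, then \eqref{e.one} gives
$$|\Phi(\gamma)-\Phi(\wt\gamma)|\le C_n|\Phi|_0\,d_F(\sigma,\tau)^\alpha.$$
Otherwise, take any $d$ with $d_F(\sigma,\tau)<d\le d_n$, and a matching $g$ with $|\sigma-\tau\circ g|\le d$. Let $\Delta:=e^{\Lambda n}d$.

Call an arc of $\gamma$ or $\wt\gamma$ \emph{narrow} if its images under $f^{-k}$, $0\le k\le n$, all have diameter at most $\eps$. By Lemma \ref{l.yomdin}(a), narrow arcs have $\kappa\le Ce^{\delta n}$. By the choice of $d_n$, every arc of diameter at most $12\Delta$ is narrow.

Cover ${\rm Bad}_n(\sigma)$ by $n$-cells of $\sigma$, and ${\rm Bad}_n(\tau)$ by $n$-cells of $\tau$, as in Proposition \ref{p.bad}. Divide each cell into $\lceil2/\eps\rceil$ equal parts, which we call \emph{bad intervals}. The arc of $\sigma$ or $\tau$ over a bad interval keeps diameter at most $\eps/2$ during $n$ iterations.

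Cut $[0,1]$ at the endpoints of the bad intervals of $\sigma$, and at the $g$-preimages of the endpoints of those of $\tau$. We get $m\le Ce^{(h-c)n}$ intervals $J$. For each of them we estimate
$$
e_J:=\bigl|\Phi(\gamma|_J)-\Phi(\wt\gamma|_{g(J)})\bigr| .
$$

\noindent
\emph{Case 1: $J$ lies in a bad interval of $\sigma$, or $g(J)$ lies in a bad interval of $\tau$, or $\len(\gamma|_J)<10\Delta$.} Matched points stay within distance $\Delta\le\eps/12$ during $n$ iterations. So in each of the three situations both $\gamma|_J$ and $\wt\gamma|_{g(J)}$ are narrow. By \eqref{e.two},
$$
e_J\le Ce^{\delta n}\Delta^\alpha\|\Phi\| .
$$

\noindent
\emph{Case 2: all other $J$.} The interiors of $J$ and $g(J)$ contain no bad parameters. Since the good sets are closed, Lemma \ref{l.slide} applies. The four arcs that it removes are narrow. Using \eqref{e.one} for them, and \eqref{e.two} for the remaining curves, we get
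$$
e_J\le Ce^{\delta n}\Delta^\alpha\|\Phi\|+\bigl(\kappa(\gamma|_J)+\kappa(\wt\gamma|_{g(J)})\bigr)(2e^{-nh/4}d)^\alpha\|\Phi\| .
$$

Now sum over $J$. The numbers $\kappa(\gamma|_J)+\kappa(\wt\gamma|_{g(J)})$ add up to at most $\kappa(\gamma)+\kappa(\wt\gamma)+2m$. So by \eqref{e.total},
$$
e^{-nh}|\Phi(\gamma)-\Phi(\wt\gamma)|\le C\Bigl(e^{(\delta+\alpha\Lambda-c)n}+e^{(2\delta-\alpha h/4)n}\Bigr)\|\Phi\|\,d^\alpha ,
$$
where $C$ does not depend on $n$. Both exponents are negative by \eqref{e.constants}. It remains to let $d$ decrease to $d_F(\sigma,\tau)$.
\end{proof}

\section{Exponential Mixing}\label{s.mixing}

\subsection{Length and Multiplication}\label{ss.mult}

\begin{lemma}\label{l.length}
The functional $\len$ belongs to $\B$.
\end{lemma}

\begin{proof}
Let $\sigma,\tau$ be unit curves with $d_F(\sigma,\tau)<d$. Since $|\sigma''|\le1$, the length of $\sigma$ over an interval of size $1/k$ exceeds the length of the chord by at most $1/k^2$. Compare the inscribed polygon with vertices $\sigma(i/k)$ to the matching polygon inscribed in $\tau$. This gives
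$$\len(\sigma)\le\len(\tau)+2kd+1/k.$$
For $d\le1$, take $k=\lceil d^{-1/2}\rceil$. By symmetry, $|\len(\sigma)-\len(\tau)|\le5\sqrt d\le5d^\alpha$. For $d>1$ this bound is trivial, as both lengths are at most $1$.
\end{proof}

For $\Phi\in\B$ and a curve $\sigma:[a,b]\to M$, let $\Phi_\sigma(t):=\Phi(\sigma|_{[a,t]})$, with $\Phi_\sigma(a):=0$. This function is continuous by \eqref{e.one}. So for Lipschitz $F:M\to\R$, the Riemann--Stieltjes integral
$$
(F\Phi)(\sigma):=\int_a^bF\circ\sigma\,d\Phi_\sigma
$$
exists. It is additive in $\sigma$ and invariant under increasing affine reparametrizations. Directly from the definition,
\begin{equation}\label{e.commute}
L(F\Phi)=(F\circ f)\,L\Phi .
\end{equation}
If $\Phi\ge0$, then $d\Phi_\sigma$ is a positive non-atomic measure, and so $F(G\Phi)=(FG)\Phi$ for Lipschitz $F,G$.

\begin{lemma}\label{l.mult}
We have $F\Phi\in\B$, and $\|F\Phi\|\le C\|F\|_1\|\Phi\|$, where $\|F\|_1$ is the Lipschitz norm and $C$ depends only on $M$.
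\end{lemma}

\begin{proof}
Assume $\|F\|_1=\|\Phi\|=1$. Let $g$ be a matching of unit curves $\sigma,\tau$, with $|\sigma-\tau\circ g|\le d$ and $0<d\le\diam M$. Choose $0=t_0<\dots<t_k=1$, with $k\le2/d+2$, such that all the increments of $t_i$ and of $g(t_i)$ are at most $d$. Put
$$
u_i:=F(\sigma(t_i)),\quad v_i:=F(\tau(g(t_i))),\quad U_i:=\Phi_\sigma(t_i),\quad V_i:=\Phi_\tau(g(t_i)).
$$
The function $F\circ\sigma$ has total variation at most $1$, and $\Phi_\sigma$ oscillates by at most $d^\alpha$ on each $[t_{i-1},t_i]$. Integrating by parts on each of these intervals, we find that $(F\Phi)(\sigma)$ is within $d^\alpha$ of $\sum u_i(U_i-U_{i-1})$. Likewise, $(F\Phi)(\tau)$ is within $d^\alpha$ of $\sum v_i(V_i-V_{i-1})$.

With $W_i:=U_i-V_i$, the difference of these two sums is
$$
\sum u_i(W_i-W_{i-1})+\sum(u_i-v_i)(V_i-V_{i-1}).
$$
We have $W_0=0$ and $|W_i|\le d^\alpha$. Summation by parts then bounds the first term by $2d^\alpha$. The second is bounded by $kd^{1+\alpha}\le Cd^\alpha$.
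\end{proof}

\subsection{Exponential Polynomials}
By Theorem \ref{t.A}, the spectrum of $L$ in $\{|z|\ge1\}$ is a finite set $Z$ of eigenvalues of finite algebraic multiplicity. The rest of the spectrum lies in a smaller disc. So there are $\theta_0\in(0,1)$ and polynomials $Q_z$, whose coefficients are bounded operators, such that
\begin{equation}\label{e.spectral}
L^n=\sum_{z\in Z}z^nQ_z(n)+R_n,\qquad\|R_n\|\le C\theta_0^n\qquad(n\geq 0).
\end{equation}
We will not need to know whether $1$ is simple, or whether $Z$ has other elements. The following observation is enough.

\begin{lemma}\label{l.exp}
Let $u_n=\sum_{z\in Z}z^nq_z(n)+o(1)$, where the $q_z$ are polynomials with coefficients in a Banach space. Set $q_z:=0$ for $z\notin Z$.
\begin{enumerate}[(1)]
\item Suppose that some $q_z$ is non-zero. Let $\lambda$ be the largest modulus of such a $z$, and $p$ the largest degree of a $q_z$ with $|z|=\lambda$. For $|z|=\lambda$, the coefficient of $n^p$ in $q_z$ is
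$$
v_z=\lim_{N\to\infty}\frac1N\sum_{n=1}^Nn^{-p}z^{-n}u_n .
$$
\item If $(u_n)$ is bounded, then its Ces\`aro means converge to $q_1(0)$.
\item If $u_n\to0$, then every $q_z$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $n^{-p}z^{-n}u_n=\sum_{|w|=\lambda}(w/z)^nv_w+o(1)$, and averaging gives (1). In the setting of (1), some $v_z$ is non-zero. So $u_n$ cannot tend to zero, and it can be bounded only if $\lambda=1$ and $p=0$. This proves (3) and (2).
\end{proof}

\subsection{The Measure of Maximal Entropy (Theorem \ref{t.B})}\label{ss.MME}
\leavevmode

\smallskip\noindent
\emph{Step 1: a non-negative eigenvector.} Apply \eqref{e.spectral} to $\len\in\B$. If all the polynomials $Q_z(n)\len$ were zero, then every curve would satisfy $\len(f^n\circ\sigma)=O(e^{nh}\theta_0^n)$, contrary to (F4). So Lemma \ref{l.exp}(1) applies to $u_n:=L^n\len$. It gives $\lambda\ge1$ and vectors $v_z\in\B$, $|z|=\lambda$, which are not all zero.

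Since $u_n\ge0$, the formula for $v_z$ shows that $|v_z(\sigma)|\le v_\lambda(\sigma)$ for every curve $\sigma$. Thus $\Phi_*:=v_\lambda$ is non-negative and non-zero. The same formula, applied to $Lu_n=u_{n+1}$, gives $L\Phi_*=\lambda\Phi_*$.

Fix a unit curve $\sigma$ with $\Phi_*(\sigma)>0$, and normalize $\Phi_*$ so that $\Phi_*(\sigma)=1$. Let $\mathfrak m$ be the probability measure on $[0,1]$ with distribution function $(\Phi_*)_\sigma$.

\smallskip\noindent
\emph{Step 2: the measure $\mathfrak m$ equidistributes to $\mu$.} If $f^n\circ\sigma|_J$ is unit, then
$$\mathfrak m(J)=\lambda^{-n}e^{-nh}\,\Phi_*(f^n\circ\sigma|_J)\le \lambda^{-n}e^{-nh}\|\Phi_*\|.$$
For $r'\ge r$, every $r'$-unit curve is $r$-unit. Hence, for every Borel set $E\subset[0,1]$ and every $r'\ge r$,
$$
\mathfrak m(E)\le\lambda^{-n}e^{-nh}\|\Phi_*\|\,N_n^{r'}(\sigma,E).
$$
The curve $\sigma$ can be cut into finitely many $r'$-unit arcs, so the bounds of Lemma \ref{l.entropy} hold for $N_n^{r'}(\sigma,\cdot)$.

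Part (1) of that lemma gives $\lambda\le e^{2\delta_{r'}}$. As $r'$ is arbitrarily large, $\lambda=1$. Let $F$ be continuous. Part (2), applied to $F$ and $-F$, shows that $\frac1nS_nF\circ\sigma\to\mu(F)$ in $\mathfrak m$-probability. These functions are uniformly bounded, so
\begin{equation}\label{e.equi}
\frac1n\sum_{k=0}^{n-1}\int F\circ f^k\circ\sigma\,d\mathfrak m\longrightarrow\mu(F).
\end{equation}

\smallskip\noindent
\emph{Step 3: the functional $\ell$.} Let $F$ be Lipschitz. By \eqref{e.commute} and $L\Phi_*=\Phi_*$,
$$
\int F\circ f^k\circ\sigma\,d\mathfrak m=\bigl(L^k(F\Phi_*)\bigr)(\sigma).
$$
This sequence is bounded by $\sup|F|$. By \eqref{e.spectral} and Lemma \ref{l.exp}(2), its Ces\`aro means converge to $\ell(F\Phi_*)$, where
$$\ell(\Phi):=\bigl(Q_1(0)\Phi\bigr)(\sigma).$$
The functional $\ell$ is bounded on $\B$. Comparing with \eqref{e.equi}, we get $\mu(F)=\ell(F\Phi_*)$.\qed

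\subsection{Decay of Correlations (Theorem \ref{t.main})}\label{ss.end}
Suppose first that $\vf$ and $\psi$ are Lipschitz. By Theorem \ref{t.B} and \eqref{e.commute},
$$
\mu\bigl(\vf\cdot(\psi\circ f^n)\bigr)=\ell\bigl(\vf\cdot(\psi\circ f^n)\Phi_*\bigr)=\ell\bigl(\vf\cdot L^n(\psi\Phi_*)\bigr).
$$
Insert \eqref{e.spectral}, and note that $1\in Z$. We obtain
$$
\mu\bigl(\vf\cdot(\psi\circ f^n)\bigr)-\mu(\vf)\mu(\psi)=\sum_{z\in Z}z^nq_z(n)+\ell\bigl(\vf\cdot R_n(\psi\Phi_*)\bigr),
$$
with scalar polynomials $q_z$. By Lemma \ref{l.mult}, the last term is at most $C\|\vf\|_1\|\psi\|_1\theta_0^n$ in absolute value, where $C$ does not depend on $\vf$ or $\psi$. The left-hand side tends to zero, because $\mu$ is mixing (F1). So all the $q_z$ vanish, by Lemma \ref{l.exp}(3). This proves the theorem for $\beta=1$, and hence for all $\beta\ge1$.

Now let $0<\beta<1$, and assume $\|\vf\|_\beta=\|\psi\|_\beta=1$. For $0<\eta\le1$, put
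$$
\vf_\eta(x):=\inf_{y\in M}\bigl\{\vf(y)+\eta^{\beta-1}|x-y|\bigr\}.
$$
Then $|\vf-\vf_\eta|\le\eta^\beta$ and $\|\vf_\eta\|_1\le3/\eta$. Define $\psi_\eta$ in the same way. The Lipschitz case gives
$$
\bigl|\mu\bigl(\vf\cdot(\psi\circ f^n)\bigr)-\mu(\vf)\mu(\psi)\bigr|\le C\bigl(\eta^\beta+\eta^{-2}\theta_0^n\bigr).
$$
Taking $\eta=\theta_0^{n/3}$, we obtain Theorem \ref{t.main} with $\theta=\theta_0^{\beta/3}$.\qed

\end{document}
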